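\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\ZZ{\mathbb Z[\tfrac12]}
\newcommand\bA{\mathbb A}
\newcommand\LL{\mathbb L}
\newcommand\TT{\mathbb T}
\newcommand\bL{\mathbf L}
\newcommand\bZ{\mathbf Z}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\fC{\mathfrak C}
\newcommand\wt{\widetilde}
\newcommand\Ob{\overline\Omega}
\newcommand\To{\longrightarrow}
\newcommand\MF{\mathrm{MF}}
\newcommand\Coh{\mathrm{Coh}}
\newcommand\DR{\mathrm{DR}}
\newcommand\Crit{\mathbf{Crit}}
\newcommand\red{\mathrm{red}}
\newcommand\vir{\mathrm{vir}}
\newcommand\At{\mathrm{At}}
\newcommand\ch{\operatorname{ch}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
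\newcommand\Ext{\operatorname{Ext}}
\newcommand\vdim{\operatorname{vdim}}

\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}

\title{Lagrangian sheaves and the Joyce-Safronov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a $(-1)$-shifted Lagrangian in a critical locus we attach a cohomological functor from matrix factorisations to $\Z/2$-graded coherent sheaves on the Lagrangian, twisted by the stack of spin structures. It lifts the $K$-theoretic Lagrangian classes of Choa-Oh and Cao-Toda-Zhao, and makes them integral in the spin case. It needs no resolution property, no Deligne-Mumford hypothesis and no condition on the virtual dimension.

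The Joyce-Safronov conjecture predicts that the local Clifford factorisations themselves glue. We show that this is false, for a spin Lagrangian supported on a smooth projective fourfold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Joyce-Safronov conjecture}
Let $f$ be a function on a smooth space $U$. Let $\bL\to\Crit(f)$ be a $(-1)$-shifted Lagrangian with classical truncation $L$, and assume that $f$ vanishes on $L_\red$. Joyce and Safronov found local models for $\bL$, each of which carries a Clifford factorisation. They conjectured \cite[Conjecture 1.2]{JS} that the local models glue to an object
$$
\mu_\bL\in\MF(U,f)
$$
when $U$ and $\bL$ are schemes, the Lagrangian is proper, oriented and spin, and $\vdim\bL-\dim U$ is even. In the dual formulation of Choa and Oh \cite{CO}, the Lagrangian should give a functor from $\MF(U,f)$ to complexes on $L$.

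For general $(U,f)$, the known results concern $K$-groups. Choa-Oh \cite{CO} and Cao-Toda-Zhao \cite{CTZ} construct a homomorphism
\begin{equation}\label{Kclass}
K\big(\MF(U,f)\big)\To K_0\big(L,\ZZ\big).
\end{equation}
Both assume that $L\to U$ is Deligne-Mumford (DM), oriented and of even virtual dimension. Both also need a global resolution of the tangent complex by vector bundles. Our first result drops these hypotheses and replaces the homomorphism by a functor.

\begin{thm*}[Theorem \ref{thm:functor}, Corollary \ref{cor:K}]
Let $\bL\to\Crit(f)$ be any Lagrangian as above, where $U$ and $\bL$ may be Artin stacks. There is a canonical stack $\wt L\to L$, a $\mu_2$-gerbe over a double cover, whose sections are the spin structures. There is a canonical cohomological functor
$$
\cH:D^{\mathrm{abs}}\Coh(U,f)\To\Coh^{\Z/2}(\wt L),
$$
given on every cutout model by \eqref{local} below. If $L$ is Noetherian and spin, it induces a homomorphism
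$$
K\big(\MF(U,f)\big)\To K_0(L)\qquad\text{or}\qquad K\big(\MF(U,f)\big)\To K_0(L)/2,
$$
according as the virtual dimension of $\bL\to U$ is even or odd.
\end{thm*}

Here $\Coh(U,f)\supset\MF(U,f)$ is the category of coherent factorisations. A functor is \emph{cohomological} if it is additive, commutes with the shift, and takes exact triangles to exact hexagons.

\subsection*{Cutout model}
In the models of \cite[Example 3.6]{JS}, $L$ is the zero locus of a section $s$ of an orthogonal bundle $(E,q)$ on a space $V$. The space $V$ has a smooth map $p:V\to U$, and $q(s,s)=p^*f$. Let $S$ be a spinor bundle of $E$, twisted by a square root of $\det T^*_{V/U}$. Clifford multiplication by $s$ makes $S$ a factorisation $(S,s)$ of $-p^*f$. Its tensor product with $p^*F$ is a $2$-periodic complex, and we set
\begin{equation}\label{local}
\cH(F)=\cH^\bullet\big((S,s)\otimes p^*F\big).
\end{equation}
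On a single model, this is the functor displayed in the introduction of \cite{CO}.

\subsection*{Globalisation}
Earlier constructions replace $V$ by the normal cone of $L$. We stay on $V$, where \eqref{local} is visibly cohomological.\footnote{We use the specialisation of \cite{CO} only on objects, and only in Section \ref{sec:K}. It does not appear to preserve cones. For $\{0\}\subset\bA^1$ and $f=0$, it sends the morphism $x:\cO\to\cO$ to zero, but it sends the cone of $x$ to a Koszul complex with torsion cohomology.} Two models on the same $V$ are locally related by an isometry, which is not unique. The main point is that the ambiguity acts trivially on \eqref{local}. The derived structure of $\bL$ supplies a primitive for the ambiguity, and we turn this primitive into a first order differential operator along the fibres of $p$. That operator is the required homotopy.

\subsection*{Comparison}
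For schemes one can dispense with the spin structure by inverting $2$.

\begin{thm*}[Theorem \ref{thm:schemes}]
Let $L$ be a scheme of finite type, and let $\bL\to U$ be oriented of even virtual dimension. Then $\cH$ induces a homomorphism \eqref{Kclass}, with no resolution hypothesis. It equals the classes of \cite{CO} and of \cite{CTZ} whenever they are defined. For $(U,f)=(\Spec\C,0)$ and $L$ quasi-projective, it sends $1$ to the virtual structure sheaf $\widehat\cO^{\vir}_L$ of \cite{OT}.
\end{thm*}

\subsection*{Counterexample}
It remains to ask whether the complexes glue, and not only their cohomology. When $L\to U$ is a closed immersion we can take $V$ open in $U$. The conjecture then asks for a matrix factorisation on $U$ which is locally isomorphic to $(S,s)$.

\begin{thm*}[Theorem \ref{thm:counter}]
There are a smooth quasi-projective sevenfold $U$, a Morse-Bott function $f$ on $U$ and a Lagrangian $\bL\to\Crit(f)$ such that
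\begin{itemize}
\item $L$ is a smooth projective fourfold and $L\to U$ is a closed immersion,
\item $\bL\to U$ is oriented, spin and of virtual dimension $-4$,
\item no matrix factorisation on $U$ is \'etale locally isomorphic to $(S,s)$.
\end{itemize}
\end{thm*}

So the Joyce-Safronov conjecture is false. Joyce and Safronov do not spell out their local object or their notion of spin structure. We take the former to be $(S,s)$, as in \cite{CO}. In the example, the shifted tangent complex is an orthogonal bundle which is spin in the classical sense. We give no general criterion for the existence of $\mu_\bL$, and we do not treat targets other than critical loci.

\subsection*{Other works}
Clifford complexes were used for localised classes by Polishchuk-Vaintrob \cite{PV}. Kool-Rennemo \cite{KR} used their cohomology sheaves on a global model. For $U=\Spec\C$, Kuhn \cite{Ku} defined spin structures on quadratic complexes, built a twisted virtual structure sheaf from the normal cone, and untwisted it after inverting $2$. Our $\wt L$ is modelled on his gerbe, and Lemma \ref{lem:w} is a variant of his untwisting.

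We rely on Park's locked forms and symplectic deformations \cite{Pa}. Lemma \ref{lem:exist} is a form of the Darboux theorems of \cite{BBJ,JS,Pa}. Gluing by stabilising charts and controlling their automorphisms is the strategy of \cite{BBDJS}. Differential operators enter the quantisation of $(-2)$-shifted symplectic structures in \cite{Pr}.

The counterexample exploits a phenomenon found by Pomerleano-Preygel and explained by Teleman \cite{Te}. For a Morse-Bott function, $\MF(U,f)$ is a deformation of the $2$-periodic derived category of the critical locus, with leading term the square of a Kodaira-Spencer class.

\subsection*{Conventions}
We work over $\C$. Stacks are $1$-Artin and locally of finite type, $\bL\to U$ is locally of finite presentation, and points are $\C$-points. Clifford algebras satisfy $e\cdot e=-q(e,e)$. Commutators and tensor products are graded. Determinant lines are graded by rank and identified by the Koszul sign rule.

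\section{Charts}\label{sec:charts}

\subsection{Locked forms}
For a morphism $X\to Y$ of derived stacks, let $\DR(X/Y)$ be the fibre of the de Rham differential $\delta:\cO_X\to\LL_{X/Y}$. Given a function $f$ on $Y$, an \emph{$f$-locking} is a null-homotopy of $f$ in $\Gamma(X,\DR(X/Y))$. These are the $f$-locked $(-2)$-shifted $2$-forms of \cite{Pa}. They satisfy descent, pull back along commutative squares, and have underlying $2$-forms.

\begin{defn}
Let $f$ be a function on a classical stack $U$. A \emph{Lagrangian over $(U,f)$} is a morphism $\bL\to U$ together with an $f$-locking whose $2$-form is nondegenerate.
\end{defn}

For smooth $U$ this is the same as an exact Lagrangian in $\Crit(f)$ \cite[Corollary 3.1.3]{Pa}. The obstruction to exactness is the class of $f|_{L_\red}$ in $H^0_{\mathrm{dR}}(L)$, so these are the Lagrangians of the Introduction. We allow singular $U$ for use in Section \ref{sec:K}.

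Let $C=\Spec A\to V=\Spec B$ be a closed immersion, with $V$ classical. A \emph{model} of $A$ is a cdga which is free over $A^0=B$ on generators of negative degree. Put $\Omega=\Omega_{A/B}$, and view $\delta:A\to\Omega$ as a derivation of degree $0$ commuting with the differential $d$. Its kernel is $B$. So the fibre of $B\to\DR(C/V)$ is $\Ob[-2]$, where $\Ob=\Omega/\delta A$ lies in degrees $\le-2$. Therefore
\begin{itemize}
\item a locking is an element $\sum a_i\,\delta b_i$ of $\Ob^{-2}=\Sym^2A^{-1}$, and the function it locks is $\sum da_i\,db_i$,
\item a path between two lockings is an element of $\Ob^{-3}$ whose differential is their difference,
\item two such paths are homotopic if they agree modulo $d\Ob^{-4}$.
\end{itemize}

For example, let $s$ be a section of an orthogonal bundle $(E,q)$ on $V$. Its derived zero locus $\bZ(s)$ has the model $\Lambda^\bullet E$, with $de=q(s,e)$. It has the $q(s,s)$-locking $\lambda_q=\sum e_i\,\delta e_i$, where $e_i$ is a local orthonormal basis. We write $s_i=q(s,e_i)$.

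\subsection{Frames and charts}
Fix a Lagrangian $\bL$ over $(U,f)$. We assume that $U$ is affine until the last step of Section \ref{sec:functor}.

A \emph{frame} $(C,V)$ consists of an affine derived scheme $C$ smooth over $\bL$, an affine scheme $V$ with a smooth map $p:V\to U$, and a closed immersion $C\to V$ over $U$. We write $C_0$ for the truncation of $C$, and $T=T_{V/U}$. The locking of $\bL\to U$ pulls back to a locking $\lambda_C$ of $C\to V$. ``Locally'' will mean on an \'etale neighbourhood in $V$ of any given point of $C$.

A \emph{prechart} $c=(E,q,s,\iota,\eta)$ on the frame consists of an orthogonal bundle $(E,q)$ on $V$, a section $s$ with $q(s,s)=p^*f$, a $V$-morphism $\iota:C\to\bZ(s)$, and a path $\eta$ from $\lambda_C$ to $\iota^*\lambda_q$. Precharts form an $\infty$-groupoid. An isometry $g:E\to E'$ with $gs=s'$ is \emph{admissible} if it underlies an isomorphism of precharts. Composites and inverses of admissible isometries are admissible.

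In a model, $\iota$ is a map $E\to A^{-1}$. Then $g$ is admissible if and only if there are $H_i\in A^{-2}$ with
\begin{equation}\label{adm}
\iota'(ge_i)=\iota e_i+dH_i,\qquad
\eta'-\eta\equiv\sum_iH_i\,\delta(2\iota e_i+dH_i)\mod d\Ob^{-4}.
\end{equation}
Indeed, a map out of the Koszul algebra is a null-homotopy of $s$. So every homotopy between two such maps is equivalent to one of the form $e_i\mapsto\iota e_i+t\,dH_i+dt\,H_i$. Integrating the pullback of $\lambda_q$ over $0\le t\le1$ gives the sum in \eqref{adm}.

Given an orthonormal basis $e_i$, consider the cdga
\begin{equation}\label{Aprime}
A'=\Sym_B\big(E[1]\oplus T[2]\big),\qquad de_i=s_i,\qquad dp_v=v(s):=\sum_iv(s_i)e_i,
\end{equation}
where $p_v$ is the generator corresponding to $v\in T$. We have $d^2=0$ because $q(s,s)$ is constant on the fibres of $p$.

\begin{defn}
A prechart is a \emph{chart} if locally $\iota$ extends to a map $A'\to A$ which is bijective on $H^0$ and $H^{-1}$ and surjective on $H^{-2}$.
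\end{defn}

In that case $A$ has an \emph{adapted} model, obtained from $A'$ by adjoining generators of degree $\le-3$. The cutout models of \cite{JS} are charts with $C\to\bL$ \'etale and $A=A'$.

For a chart we have $C_0=Z(s)$. At a point $x\in C$, let $K_x\subset E_x$ be the image of $ds:T_x\to E_x$. Differentiating $q(s,s)=p^*f$ twice shows that $K_x$ is isotropic. From \eqref{Aprime} we read off
\begin{equation}\label{fibres}
T_x/T_{C/U,x}\cong K_x,\qquad E_x/K_x\cong H^{-1}(\LL_{C/V}|_x),\qquad K_x^\perp/K_x\cong W_x.
\end{equation}
Here $T_{C/U,x}$ is the Zariski tangent space, and
$$
W_x:=H^{-1}(\LL_{\bL/U}|_x)=H^{-1}(\LL_{C/U}|_x)
$$
carries the quadratic form given by the $2$-form of $\bL$. In particular the rank of $E$ depends only on the frame. Admissible isometries commute with the identifications \eqref{fibres}.

\begin{lem}\label{lem:exist}
Every point of $\bL$ is in the image of a frame which has a chart.
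\end{lem}

\begin{proof}
Choose $C$ smooth over $\bL$, with a point $x$ over the given point. After shrinking, choose $V$ with $T_x=T_{C/U,x}$ and relative \'etale coordinates $y_a$. Adjoining minimal sets of generators, degree by degree, gives a model $A$ for which the differentials of $\LL_{C/U}|_x$ vanish (cf.\ \cite[Theorem 4.1]{BBJ}). Let $e_i$ be the generators of degree $-1$.

In this proof $\delta$ is taken relative to $U$. The locking of $C\to U$ is a pair $(\phi,\lambda)\in A^{-1}\oplus\Omega_{A/U}^{-2}$ with $d\phi=f$ and $d\lambda=\delta\phi$. Subtracting $(dh,\delta h)$ for a suitable $h\in A^{-2}$, we may assume that
$$
\lambda=\sum q_{ij}\,e_i\,\delta e_j+2\sum\pi_a\,\delta y_a,\qquad q_{ij}=q_{ji},\quad\pi_a\in A^{-2}.
$$
The $2$-form at $x$ is $\sum q_{ij}\,\delta e_i\,\delta e_j+2\sum\delta\pi_a\,\delta y_a$.

Since $C\to\bL$ is smooth, the cotangent complexes of $C$ and $\bL$ over $U$ have the same cohomology at $x$ in degrees $-1$ and $-2$, and $T_{C/U,x}$ surjects onto $H^0(\TT_{\bL/U}|_x)$. Nondegeneracy therefore has two consequences. The matrix $q_{ij}(x)$ is invertible, and the $\pi_a$ span the generators of degree $-2$ modulo decomposables at $x$.

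Locally we can arrange that $(q_{ij})$ is the identity. Put $s_i=de_i$. Comparing coefficients in $d\lambda=\delta\phi$ gives
$$
\phi=\sum s_ie_i,\qquad d\pi_a=\sum\partial_a(s_i)e_i.
$$
Hence $\sum s_i^2=f$, and $p_{\partial_a}\mapsto\pi_a$ defines a map $A'\to A$. Near $x$ it is bijective in degrees $0,-1$ and surjective in degree $-2$. Relative to $V$ we have $\lambda_C=\lambda_q$, so this is a chart.
\end{proof}

\subsection{Comparison of charts}

\begin{lem}\label{lem:compare}
Any two charts on the same frame are locally related by an admissible isometry.
\end{lem}

\begin{proof}
We work over the strict henselisation of $V$ at a point $x\in C$, in a model adapted to the first chart $c$. Thus $A^{-1}=E$.

For the second chart $c'$, the map $\iota':E'\to A^{-1}$ induces a surjection $E'_x\to E_x/K_x$, and $E,E'$ have the same rank. Adding to $\iota'$ a map with values in $dA^{-2}$, which replaces $c'$ by an isomorphic chart, we make $\iota'$ bijective.

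Now $c$ and $c'$ are given by nondegenerate elements $\lambda_0,\lambda_1\in\Sym^2A^{-1}$ and paths $\eta,\eta'$. With $\zeta=\eta'-\eta$ we have $\lambda_1-\lambda_0=d\zeta$. For $t\in\C$ outside a finite set, $\lambda_t=\lambda_0+t\,d\zeta$ is nondegenerate, and $(\lambda_t,\eta+t\zeta)$ defines a prechart $c_t$. The set of these $t$ is connected in the classical topology. So it suffices to show that $c_t\cong c_{t+\varepsilon}$ for small $\varepsilon$.

Write $\lambda_t=\sum e_i\,\delta e_i$ for a basis $e_i$ of $A^{-1}$. Modulo $\delta A^{-3}$, every element of $\Omega^{-3}$ lies in $\sum A^{-2}\delta e_i$. So we can write
$$
\zeta=2\sum Z_i\,\delta e_i,\qquad Z_i\in A^{-2},\qquad dZ_i=\sum Y_{ij}e_j.
$$
For a matrix $X$, put $H_i=\varepsilon\sum X_{ij}Z_j$. Then
\begin{equation}\label{moser}
\varepsilon\zeta=\sum H_i\,\delta(2e_i+dH_i)
\end{equation}
holds as soon as $(2+\varepsilon Y^{\mathsf t}X^{\mathsf t})X=2$. For small $\varepsilon$, this matrix equation has a solution at $x$ near $X=1$, with invertible Jacobian. It lifts by Hensel's lemma.

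Applying $d$ to \eqref{moser} shows that $e_i\mapsto e_i+dH_i$ is an isometry from $c_t$ to $c_{t+\varepsilon}$. It is admissible by \eqref{adm}.
\end{proof}

The next lemma gives the primitive mentioned in the Introduction.

\begin{lem}\label{lem:aut}
Let $g$ be an admissible automorphism of a chart. Locally, in an adapted model,
\begin{enumerate}
\item $(g-1)E\subset dA'^{-2}$, and $(g-1)^2=0$ at every point of $C$,
\item $\sum_ige_i\wedge e_i=d\gamma$ for some $\gamma\in A'^{-3}=\Lambda^3E\oplus(E\otimes T)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{adm}, $(g-1)e_i=dH_i$ with $H_i\in A^{-2}=A'^{-2}$. Hence $(g-1)E_x\subset K_x$. Differentiating $gs=s$ at $x$ shows that $g$ fixes $K_x$ pointwise. This proves (1).

The second equation of \eqref{adm} says that
$$
\sum H_i\,\delta(e_i+ge_i)=d\xi+\delta\gamma\quad\text{in }\Omega^{-3},
$$
for some $\xi\in\Omega^{-4}$ and $\gamma\in A^{-3}$. We may change $\xi$ by an element of $\delta A^{-4}$, absorbing the difference into $\gamma$. So we may assume that $\xi$ lies in the subcomplex spanned over $A$ by the $\delta e_i$ and $\delta p_v$. Then $\delta\gamma$ lies in this subcomplex too. Thus $\gamma$ involves no generator of degree $-3$, that is, $\gamma\in A'^{-3}$.

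Now apply $d$ and use that $g$ is orthogonal:
$$
\delta(d\gamma)=\sum(ge_i-e_i)\,\delta(e_i+ge_i)=\sum\big(ge_i\,\delta e_i-e_i\,\delta(ge_i)\big)=\delta\Big(\sum ge_i\wedge e_i\Big).
$$
Since $\delta$ is injective on $A^{-2}$, this proves (2).
\end{proof}

\subsection{Stabilisation}\label{sec:stab}
A \emph{morphism of frames} $(C',V')\to(C,V)$ is a commutative square in which $C'\to C$ is smooth over $\bL$ and $r:V'\to V$ is smooth over $U$. Then $C'\to C\times_VV'$ is a closed immersion of smooth $C$-schemes. So locally $C'$ has a model
$$
(A\otimes_B\cO_{V'})[\epsilon_1,\dots,\epsilon_k],\qquad d\epsilon_j=z_j,
$$
where the $z_j$ are part of a system $(z,w)$ of \'etale coordinates of $V'$ over $V$.

Given a chart $c$ on $(C,V)$, define its \emph{stabilisation} $c'$ by
$$
E'=r^*E\oplus\bigoplus_j\langle u_j,u_j^*\rangle,\qquad s'=s+\sum z_ju_j,\qquad\iota'(u_j)=0,\qquad\iota'(u_j^*)=\epsilon_j.
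$$
Here $u_j,u_j^*$ are hyperbolic pairs, and $\iota'=\iota$ on $r^*E$. Since $\iota'^*\lambda_{q'}=\iota^*\lambda_q$, we can take the path of $c'$ to be the pullback of $\eta$.

This prechart is a chart. Indeed, the new generators in \eqref{Aprime} satisfy $dp_{\partial/\partial z_j}=u_j$ and $dp_{\partial/\partial w}=0$, and we send them to zero. The subbundle $N=\langle u_j\rangle$ is isotropic, $N^\perp/N=r^*E$, and $s'$ is a section of $N^\perp$ lifting $r^*s$. On $C'_0$, the derivative of $s'$ identifies $N$ with the normal bundle of $C'$ in $C\times_VV'$.

\begin{lem}\label{lem:stab}
The stabilisations given by two choices of $(z,\epsilon)$ are locally related by an admissible isometry which preserves $N$ and induces the identity on $N^\perp/N$. If $g$ is an admissible isometry on $(C,V)$, then $r^*g\oplus1$ is admissible. A stabilisation of a stabilisation is a stabilisation for the composite morphism.
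\end{lem}

\begin{proof}
Use the model given by the first choice, with $A$ adapted to $c$. The second choice is $\epsilon'_j=\sum M_{jl}\epsilon_l+a_j$, with $a_j\in r^*E$ and $M$ invertible near the point. Acting by $M$ and its inverse transpose on the hyperbolic summand, we reduce to $M=1$. Then the isometry
\begin{equation}\label{eichler}
u_j\mapsto u_j,\qquad e\mapsto e-\sum_jq(e,a_j)u_j,\qquad u_j^*\mapsto u_j^*+a_j-\tfrac12\sum_lq(a_j,a_l)u_l
\end{equation}
intertwines the two maps $\iota'$. It satisfies \eqref{adm} with $H=0$.

For $r^*g\oplus1$, extend the $H_i$ of \eqref{adm} by zero. For the last claim, take the union of the two sets of equations.
\end{proof}

\section{Clifford factorisation}\label{sec:cliff}

\subsection{Spinors}
Let $(E,q)$ be an orthogonal bundle. Let $E^+$ be $E$ or the orthogonal sum $E\oplus\cO$, whichever has even rank $2n$. Let $\cK$ be a graded line bundle.

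\begin{defn}
A \emph{spinor} for $(E,\cK)$ is a $\Z/2$-graded $Cl(E^+)$-module $S$, locally free of rank $2^n$, with a perfect pairing $S\otimes S\to\cK$ satisfying
$$
\langle e\cdot\psi,\chi\rangle=(-1)^{\deg\cK}\langle\psi,e\cdot\chi\rangle\qquad\text{for all }e\in E^+.
$$
We write $\Sigma(E,\cK)$ for the stack of spinors and even isometric module isomorphisms.
\end{defn}

The algebra $Cl(E^+)$ is Azumaya. So spinors exist \'etale locally, they are locally unique up to a shift of parity, and their automorphisms are $\pm1$. The parity is fixed by an orientation of $E$, through the action of the volume element. Thus $\Sigma(E,\cK)$ is a $\mu_2$-gerbe over the orientation double cover. A section is a spinor bundle twisted by $\sqrt\cK$, although the two factors need not exist separately.

\subsection*{Isotropic reduction}
Let $N\subset E$ be an isotropic subbundle. The subbundle $S^N\subset S$ annihilated by $N$ equals $\det N\cdot S$. It is a spinor for $(N^\perp/N,\det N\otimes\cK)$, with pairing
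$$
\langle k\cdot\psi,\chi\rangle:=k\otimes\langle\psi,\chi\rangle,\qquad k\in\det N,\quad\psi\in S,\quad\chi\in S^N.
$$
This gives an equivalence of the stacks of spinors. The formula shows that for $N_1\subset N$, reducing by $N_1$ and then by $N/N_1$ is the same as reducing by $N$.

\subsection{Cohomology on a chart}
A \emph{spinor on a chart} $c$ is a spinor $S$ on $C_0$ for the pair formed by $E|_{C_0}$ and
$$
\cK_c=\det T^*_{V/U}\otimes\det T_{C/\bL}.
$$
By \eqref{fibres}, its reduction by $K_x$ is a spinor $S_x^\red$ for
$$
W_x\qquad\text{and}\qquad\det H^0(\LL_{\bL/U}|_x)\otimes\det H^1(\LL_{\bL/U}|_x)^*.
$$
This pair depends only on the image of $x$ in $L$.

For $F\in\Coh(U,f)$, give $Cl(E)\otimes p^*F$ the differential $D=s\cdot+\,d_F$. We have $D^2=0$, and $[D,e_i]=-2s_i$ for left multiplication by $e_i$. So the cohomology is killed by the ideal $I=(s_i)$. It is a coherent right $Cl(E)$-module on $C_0$, and we define
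$$
\cH_c(S,F)=\cH^\bullet\big(Cl(E)\otimes p^*F\big)\otimes_{Cl(E)}S.
$$
Locally $S$ extends to a Clifford module on $V$, which is projective over $Cl(E)$. Then $\cH_c(S,F)$ is the cohomology of $(S\otimes p^*F,D)$, as in \eqref{local}.

Let $g:c\to c'$ be admissible, and let $\phi:S\to S'$ be an isomorphism of spinors covering $g$. The pair $(g,\phi)$ induces isomorphisms $\phi_x:S_x^\red\to S_x'^{\red}$ and $\cH_c(S,F)\to\cH_{c'}(S',F)$. The following result says that the former determine the latter.

\begin{prop}\label{prop:rigid}
Let $(g,\phi)$ be an automorphism of $(c,S)$. Then $x\mapsto\phi_x$ is a locally constant sign, and $(g,\phi)$ acts on $\cH_c(S,F)$ by the same sign.
\end{prop}

\begin{proof}
Work locally in an adapted model. Extend $S$ to $V$ as a constant Clifford module for the basis $e_i$. Then each $v\in T$ acts on $S\otimes p^*F$ by differentiation, and commutes with $d_F$. For $\beta\in\Lambda^\bullet E$, write $\widehat\beta\in Cl(E)$ for its antisymmetrisation. We have
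\begin{equation}\label{homotopies}
[D,\widehat\beta]=-2\,\widehat{d\beta},\qquad[D,v]=-v(s).
\end{equation}
In particular, Clifford multiplication by any element of $dA'^{-2}\subset E$ anticommutes with $D$ and is zero on cohomology.

For $X\in\mathfrak{so}(E)$, put $\rho(X)=-\frac14\sum Xe_i\cdot e_i$. Then $[\rho(X),e]=Xe$, and $\rho(X)$ is skew for the pairing on $S$. If $Xs=0$, it commutes with $D$.

\smallskip\noindent\emph{Step 1.} Let $b=\frac12(g-g^{-1})$. We show that $\rho(b)$ is zero on cohomology. Lemma \ref{lem:aut}(2) gives
$$
\beta:=\sum be_i\wedge e_i=\sum ge_i\wedge e_i=d\gamma,\qquad\gamma=\gamma_3+\sum e_i\,p_{v_i},
$$
with $\gamma_3\in\Lambda^3E$ and $v_i\in T$. Comparing components,
$$
\beta=d\gamma_3-\sum e_i\wedge v_i(s),\qquad\sum s_iv_i=0.
$$
From \eqref{homotopies} and the identity $e\cdot e'=\widehat{e\wedge e'}-q(e,e')$ we get
$$
\Big[D,\ \widehat\gamma_3+2\sum e_i\,v_i\Big]=-2\widehat\beta-2\sum v_i(s_i).
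$$
Taking the divergence of $\sum s_iv_i=0$ in \'etale coordinates gives
$$
\sum v_i(s_i)=-\sum s_i\operatorname{div}v_i\ \in\ I.
$$
So $\widehat\beta=-4\rho(b)$ is zero on cohomology.

\smallskip\noindent\emph{Step 2.} Complete at a point $x\in C$. The terms of the complex are coherent and $D$ is $\cO_V$-linear, so completion commutes with cohomology. By Lemma \ref{lem:aut}(1), the series $X=\log g$ converges. We have $Xs=0$ and
$$
X=\operatorname{arsinh}b=b+b\,\varphi(b)\,b
$$
for an odd power series $\varphi$. Since $b$ is skew,
$$
\rho\big(b\,\varphi(b)\,b\big)=\tfrac14\sum b\varphi(b)e_i\cdot be_i.
$$
Both factors in each term lie in $bE\subset dA'^{-2}$, so this operator is zero on cohomology. With Step 1, $\rho(X)$ is zero on cohomology.

At $x$, the map $X=g-1$ is skew with image in $K_x$. Hence $\rho(X)_x\in K_x\cdot K_x$, which is nilpotent and kills $S_x^\red$. So $\exp\rho(X)$ converges to an isometry covering $g$. It is the identity both on $S_x^\red$ and on the completed cohomology. On the formal neighbourhood of $x$ in $C_0$ we must have $\phi=\pm\exp\rho(X)$. Thus $\phi$ acts by one and the same sign on $S_x^\red$ and on the completed stalk of $\cH_c(S,F)$.

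Finally, on the reduced scheme underlying $C_0$, the finite sum $\exp\rho(g-1)$ is an isometry covering $g$ which is the identity on every $S_x^\red$. It differs from $\phi$ by a locally constant sign.
\end{proof}

\subsection*{Stabilisation}
Let $c'$ be a stabilisation of $c$, as in Section \ref{sec:stab}. The description of $N$ as a normal bundle gives $\det N\otimes\cK_{c'}\cong\cK_c|_{C'_0}$. So a spinor $S$ on $c$ determines a spinor $S'$ on $c'$ with $S'^N=S|_{C'_0}$. By transitivity of reduction, $S'$ and $S$ have the same reductions at corresponding points.

Extend the spinors locally to $V$ and $V'$. As $s'\in N^\perp$, we have a subcomplex
$$
r^*(S\otimes p^*F)=S'^N\otimes r^*p^*F\ \subset\ S'\otimes r^*p^*F.
$$
The larger complex is the tensor product of the smaller one with the Koszul complex of $z_1,\dots,z_k$. This sequence is regular on the pullback of any $\cO_V$-module. So the inclusion induces an isomorphism
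\begin{equation}\label{stabiso}
\cH_c(S,F)|_{C'_0}\xrightarrow{\ \sim\ }\cH_{c'}(S',F).
\end{equation}
It is defined in terms of $N\subset E'$ alone. Therefore it commutes with the isometries of Lemma \ref{lem:stab}, and with composition of stabilisations.

\section{Lagrangian functor}\label{sec:functor}

Let $\bL$ be a Lagrangian over $(U,f)$, where $U$ is now any stack. A \emph{global cutout model} is a factorisation $\bL\to V\to U$ into a closed immersion and a smooth representable map, together with data $(E,q,s,\iota,\eta)$ on $V$ which are a chart locally on $V$, after base change to a smooth affine cover of $U$.

\begin{thm}\label{thm:functor}
There are a canonical $\mu_2$-gerbe $\wt L$ over a double cover of $L$ and a canonical cohomological functor
$$
\cH:D^{\mathrm{abs}}\Coh(U,f)\To\Coh^{\Z/2}(\wt L),
$$
on whose values $\mu_2$ acts with weight one. They have the following properties.
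\begin{enumerate}
\item On a chart $c$, the stack $\wt L$ pulls back to $\Sigma(E|_{C_0},\cK_c)$, and $\cH(F)$ pulls back to $\cH_c(S,F)$ for the universal spinor $S$. The same holds for a global cutout model.
\item The stack $\wt L$ commutes with any base change $U'\to U$. The functor commutes with flat pullback and with pushforward along closed immersions.
\item If $\bL\to U$ has odd virtual dimension, there is a natural isomorphism $\cH^+\cong\cH^-$.
\end{enumerate}
\end{thm}

We call a section of $\wt L\to L$ a \emph{spin structure}, and a section of the double cover an \emph{orientation}. An orientation is thus a continuous choice of orientations of the spaces $W_x$. A spin structure pulls $\cH$ back to a functor with values in $\Coh^{\Z/2}(L)$.

\begin{proof}
Assume first that $U$ is affine. Call a frame \emph{good} if it has charts locally. By Lemma \ref{lem:exist}, good frames cover $\bL$. By Section \ref{sec:stab}, a frame which maps to a good frame is good.

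\smallskip\noindent\emph{One frame.} On a good frame, consider the locally defined pairs $(c,S)$. Define an isomorphism $(c,S)\to(c',S')$ to be a family $(\phi_x:S_x^\red\to S_x'^{\red})_x$ which is locally induced by pairs $(g,\phi)$.

By Lemma \ref{lem:compare}, any two objects are locally isomorphic up to a shift of parity. By Proposition \ref{prop:rigid}, the automorphisms of an object are the locally constant signs. So the associated stack over $C_0$ is equivalent to $\Sigma(E|_{C_0},\cK_c)$ wherever a chart $c$ is defined.

Again by Proposition \ref{prop:rigid}, two pairs $(g,\phi)$ which induce the same family $(\phi_x)$ induce the same map on $\cH_c(S,F)$. These maps therefore glue and are compatible with composition. So the $\cH_c(S,F)$ form a coherent sheaf on the stack, functorially in $F$. Write $X(C,V)$ for the stack together with this functor.

\smallskip\noindent\emph{Change of frame.} By Lemma \ref{lem:stab} and \eqref{stabiso}, a morphism of good frames induces an equivalence
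\begin{equation}\label{change}
X(C,V)|_{C'_0}\simeq X(C',V'),
\end{equation}
compatibly with composition. All the coherence isomorphisms are determined by their effect on the spinors $S_x^\red$, where they are the identity.

Let $(C,V_1)$ and $(C,V_2)$ be good. The two projections from $(C,V_1\times_UV_2)$ give an equivalence $X(C,V_1)\simeq X(C,V_2)$. The frame $(C,V_1\times_UV_2\times_UV_3)$ shows that these equivalences satisfy the cocycle condition. We obtain an object $X(C)$ independent of $V$.

A smooth map $C'\to C$ of affine derived schemes extends to a morphism of frames, with $V'=V\times\bA^m$ for large $m$. The fibre product over $U$ of two such extensions is a third one, which maps to both. So \eqref{change} gives an equivalence $X(C)|_{C'_0}\simeq X(C')$ independent of the extension. Smooth descent now produces $\wt L$, and the sheaves $\cH(F)$ on it. Property (1) holds by construction. For a global cutout model, note that stabilisation along an \'etale map is just restriction.

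\smallskip\noindent\emph{Exactness.} On a chart, $F\mapsto S\otimes p^*F$ is a DG functor which preserves short exact sequences. So it takes absolutely acyclic factorisations to acyclic complexes, and exact triangles to long exact sequences. Exactness of a sequence of sheaves can be checked on charts. Hence $\cH$ is a cohomological functor on the absolute derived category.

In odd virtual dimension, $E$ has odd rank. The extra unit vector of $E^+$ then acts invertibly on $S$ and anticommutes with $D$. It commutes with all the maps above, which gives (3).

\smallskip\noindent\emph{Change of base.} Frames, charts, admissible isometries and stabilisations pull back along any map $U'\to U$ of affine schemes. Taking cohomology commutes with flat pullback and with pushforward along a closed immersion. This proves (2) for affine bases. Smooth descent on $U$ gives the theorem in general.
\end{proof}

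\section{Lagrangian class in $K$-theory}\label{sec:K}

In this section $L$ is Noetherian. Write $K(U,f)$ for the Grothendieck group of $D^{\mathrm{abs}}\Coh(U,f)$. It receives a map from $K(\MF(U,f))$.

\begin{cor}\label{cor:K}
In even virtual dimension, $F\mapsto[\cH(F)]:=[\cH^+(F)]-[\cH^-(F)]$ defines a homomorphism $K(U,f)\to K_0(\wt L)$. In odd virtual dimension, $F\mapsto[\cH^+(F)]$ defines a homomorphism $K(U,f)\to K_0(\wt L)/2$. Given a spin structure, we may replace $\wt L$ by $L$.
\end{cor}

\begin{proof}
The first claim follows from the exact hexagon of a triangle $F_1\to F_2\to F_3$. In the odd case, opposite arrows of the hexagon have isomorphic images, by Theorem \ref{thm:functor}(3). So $\sum_i[\cH^+(F_i)]$ is twice the sum of the classes of three consecutive images.
\end{proof}

\subsection{Specialisation}
Suppose now that $L\to U$ is DM with quasi-affine diagonal, and that the virtual dimension is even. Suppose also that $\TT_{\bL/U}|_L$ has a \emph{normal form}, that is, a self-dual representative
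$$
\{T\xrightarrow{\ a\ }E\xrightarrow{\ a^*\ }T^*\}
$$
by vector bundles. One exists when $L$ has the resolution property, in particular when $L$ is affine \cite[Proposition 4.1]{OT}.

Let $M^o\to\bA^1_t$ be the deformation of $U$ to the intrinsic normal cone $\fC$ of $L\to U$. Let $C_E\subset E$ be the Behrend-Fantechi cone, which is a $T$-torsor over $\fC$, and let $\tau$ be the tautological section of $E$. For a coherent factorisation $\cF$ of $f/t^2$ on $M^o$ and $c\in\C$, put
$$
[\cF_c]=[\operatorname{coker}(t-c)]-[\ker(t-c)],
$$
a class of factorisations on the fibre $M^o_c$.

\begin{prop}\label{prop:sp}
We have $\wt L\simeq\Sigma(E,\det T^*)$. If $[\cF_1]=[F]$, then
$$
[\cH(F)]=\big[\cH^\bullet\big((S,\tau)\otimes\cF_0|_{C_E}\big)\big]\ \in\ K_0(\wt L),
$$
where $S$ is the universal spinor.
\end{prop}

\begin{proof}
Let $\mathbf D\to\bA^1$ be the derived deformation space from $U$ to the total space of $\TT_{\bL/U}[1]$. By \cite[Proposition 5.1.1, Corollary 5.1.2]{Pa}, the map $\bL\times\bA^1\to\mathbf D$ has a nondegenerate $f/t^2$-locking. At $t=1$ it is the given one. At $t=0$ it is the locking of the zero section of $\TT_{\bL/U}[1]$ defined by the quadratic form.

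Base change along the natural map $M^o\to\mathbf D$ gives a Lagrangian $\bL'$ over $(M^o,f/t^2)$ with truncation $L\times\bA^1$. Double covers and $\mu_2$-gerbes are $\bA^1$-invariant, so the stack of spin structures of $\bL'$ is $\wt L\times\bA^1$.

Apply Theorem \ref{thm:functor} to $\bL'$. By property (2) and the hexagon of $t-c:\cF\to\cF$, the class $[\cH(\cF_c)]$ is the Gysin pullback of $[\cH(\cF)]$ to $\wt L\times\{c\}$. It is therefore independent of $c$. For $c=1$ it is $[\cH(F)]$.

It remains to describe the fibre $\bL'_0\to\fC$. Let $Q$ be the derived zero locus of $a^*$ in $E$. Then $\TT_{\bL/U}[1]|_L=[Q/T]$ and $\bL'_0=C_E\times_QL$. The algebra of functions on $\bL'_0$ is
$$
\Sym_{\cO_{C_E}}\big(E[1]\oplus T[2]\big),\qquad de=q(\tau,e),\qquad dp_v=a(v).
$$
The vertical vector fields of $C_E\to\fC$ translate $\tau$ by $a(T)$, so this is the algebra \eqref{Aprime}. The quadratic form on $Q$ is pulled back from $E$, so the locking relative to $C_E$ is $\lambda_q$. Thus $(C_E,E,q,\tau)$ is a global cutout model of $\bL'_0$. Both claims now follow from Theorem \ref{thm:functor}(1).
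\end{proof}

In particular, orientations in our sense are those of \cite{OT}. We normalise the correspondence by asking that $S^\Lambda$ be even for positive maximal isotropic $\Lambda\subset E$. Spin structures are the $\mathrm{Spin}^c$ structures on the normal form considered in \cite{Ku}.

\subsection{Untwisting}
Write $K^0$ for the Grothendieck group of perfect complexes.

\begin{lem}\label{lem:w}
Let $\cG$ be a $\mu_2$-gerbe over a scheme $L$ of finite type. Suppose that, Zariski locally on $L$, it has a vector bundle of weight one whose rank is a power of $2$. Then there is a unique class $w\in K^0(\cG)[\frac12]$ of weight one and rank one with $w^2=1$.
\end{lem}

\begin{proof}
Classes of even weight are classes on $L$. A class of rank zero on $L$ is nilpotent. Indeed, it vanishes on the members of a finite open cover, so it lifts to classes supported on their complements \cite{TT}, and the product of these lifts has empty support.

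If $w$ and $w'$ are two solutions, then $ww'=1+\nu$ with $\nu$ nilpotent and $\nu(2+\nu)=0$. So $\nu=0$ and $w=w'$.

For existence, it is enough to find any class $w'$ of weight one and rank one. We then take $w=w'\cdot(w'^2)^{-1/2}$, using the binomial series, whose coefficients lie in $\ZZ$. Such a class exists locally by hypothesis. Solutions on two open sets agree on the overlap, by uniqueness. They lift to a class $w'$ on the union by the Mayer-Vietoris sequence. This sequence is available because Thomason's localisation theorem holds for quasi-compact stacks with quasi-finite separated diagonal in characteristic zero \cite[Theorem A]{HR}. We conclude by induction on a finite cover.
\end{proof}

\begin{thm}\label{thm:schemes}
Let $L$ be a scheme of finite type, and let $\bL\to U$ be oriented of even virtual dimension. Let $\cG\subset\wt L$ be the gerbe given by the orientation. Then
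$$
L^{\vir}:K(U,f)\To K_0\big(L,\ZZ\big),\qquad F\longmapsto w\cdot[\cH(F)|_\cG],
$$
is a homomorphism. Given a spin structure, it is the image of the integral class of Corollary \ref{cor:K}. It agrees with the classes of \cite{CO} and \cite{CTZ} whenever they are defined. If $(U,f)=(\Spec\C,0)$ and $L$ is quasi-projective, then $L^{\vir}(\cO)=\widehat\cO^{\vir}_L$.
\end{thm}

\begin{proof}
Normal forms exist on affine open sets. Their universal spinors show that Lemma \ref{lem:w} applies. The product $w\cdot[\cH(F)|_\cG]$ has even weight, so it is a class on $L$. If $\cG=L\times B\mu_2$, then $w$ is the sign character, which gives the second claim.

Now suppose that there is a global normal form. Pull back to the bundle of positive maximal isotropic subspaces $\Lambda\subset E$. This is injective on $K_0$, since the structure sheaf pushes forward to $\cO_L$. On this bundle,
$$
S=S_\Lambda\otimes\cN,\qquad S_\Lambda=Cl(E)/Cl(E)\Lambda,
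$$
where $\cN=S^\Lambda$ is a line bundle of weight one with $\cN^2\cong\det\Lambda\otimes\det T^*$. By uniqueness, $w=\cN^{-1}\sqrt{\cN^2}$. So Proposition \ref{prop:sp} becomes
\begin{equation}\label{formula}
L^{\vir}(F)=\sqrt{\det\Lambda\otimes\det T^*}\cdot\big[\cH^\bullet\big((S_\Lambda,\tau)\otimes\cF_0|_{C_E}\big)\big],
\end{equation}
for any $\cF$ with $[\cF_1]=[F]$.

The class of \cite[Section 4]{CO} is defined by the right-hand side of \eqref{formula}, for a particular $\cF$. It is the pushforward to $M^o$ of the tautological factorisation on the closure of the graph of $d_F/t$. This proves the first comparison.

Next let $F$ be a coherent sheaf on $Z(f)$, placed in even degree. Take for $\cF$ an extension without $t$-torsion to the deformation space of $L\to Z(f)$, with zero differential. Then $\cF_0$ is the usual specialisation of $F$, and $\tau$ is isotropic on its support. For an isotropic section, the cohomology of the twisted Clifford complex computes the localised square root Euler class; see \cite{OS} and \cite[Section 3]{CO}. So \eqref{formula} is the square root virtual pullback of $F$.

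For $U=\Spec\C$ and $F=\cO$ this is the definition of $\widehat\cO^{\vir}_L$ \cite[Definition 5.9]{OT}. In the setting of \cite{CTZ}, the classes of sheaves on $Z(f)$ generate the source of the critical pullback, and the critical pullback of such a class is its square root virtual pullback \cite[Section 1.2]{CTZ}. This proves the second comparison.
\end{proof}

\section{Counterexample}\label{sec:counter}

\subsection{The critical model}
Let $A_1=A_2$ be a principally polarised abelian surface with endomorphism ring $\Z$. Let $\Gamma$ be an elliptic curve, and put
$$
X=A_1\times A_2\times\Gamma.
$$
The N\'eron-Severi group of $X$ is freely generated by the polarisations $\theta_1,\theta_2$, the pullback $\theta_3$ of a point of $\Gamma$, and the Poincar\'e class $P\in H^1(A_1)\otimes H^1(A_2)$.

Take a smooth affine curve through $A_1$ in a fine moduli space of principally polarised abelian surfaces, in a general tangent direction. The tangent space of the moduli space consists of the symmetric maps $H^{1,0}(A_1)\to H^{0,1}(A_1)$. So the Kodaira-Spencer class of the resulting family $\mathcal A$ is an invertible such map. Shrinking the curve, choose an \'etale coordinate $t$ on it which vanishes only at $A_1$.

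Let $Y=\mathcal A\times A_2\times\Gamma$. It is a projective family with central fibre $X$, and we denote its Kodaira-Spencer class by $\kappa\in H^1(T_X)$. Put
$$
U=Y\times\bA^1_z,\qquad x=t+z,\qquad y=t-z,\qquad f=xy.
$$
Then $f$ is Morse-Bott with critical locus $X=\{x=y=0\}$. The divisors $Y_1=\{y=0\}$ and $Y_2=\{x=0\}$ are both isomorphic to the family $Y$.

Contraction with $\kappa$ is a derivation of $\bigoplus H^q(X,\Omega^p)$. It kills $\theta_1,\theta_2,\theta_3$, since these classes extend to $Y$. The class
$$
\omega:=\kappa\lrcorner P\ \in\ H^{0,1}(A_1)\otimes H^{0,1}(A_2)
$$
is a nondegenerate tensor. Hence $\omega^2\ne0$ in $H^4(A_1\times A_2,\cO)$.

Choose a very ample line bundle $\ell_0$ on $X$ in whose class $P$ has nonzero coefficient. Let $\ell=\ell_0^2$, and let $L\subset X$ be a smooth divisor in $|\ell|$. Since $\ell$ has positive degree on $\Gamma$, the K\"unneth formula gives
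\begin{equation}\label{nonzero}
\omega^2\cdot c_1(\ell)\ne0\quad\text{in }H^5(X,\Omega^1).
\end{equation}

\subsection{The Lagrangian}
On a small affine open set $V\subset U$, the ideal of $L$ is $(x,y,\sigma)$ for some function $\sigma$. Let $E$ be free on isotropic vectors $a,b,u,u^*$, whose only nonzero pairings are $q(a,b)=\frac12$ and $q(u,u^*)=1$. Put
\begin{equation}\label{model}
s=xa+yb+\sigma u.
\end{equation}
Then $q(s,s)=f$, so $(\bZ(s),\lambda_q)$ is a Lagrangian over $(V,f)$.

\begin{lem}\label{lem:lag}
These local Lagrangians glue to a Lagrangian $\bL$ over $(U,f)$ with truncation $L$. It has virtual dimension $-4$ over $U$, and it is oriented and spin.
\end{lem}

\begin{proof}
Two choices of $\sigma$ differ locally by a unit and an element of $(x,y)$. Rescaling $u,u^*$ and applying an isometry of the form \eqref{eichler} takes one section \eqref{model} to the other. So any two local models are locally isomorphic. Lagrangians satisfy descent. It therefore suffices to show that the automorphism space of a model is contractible.

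The Koszul algebra $A=\Lambda^\bullet E$ has $H^0=\cO_L$ and $H^{-1}=\cO_L\cdot u$, and no other cohomology. Its endomorphisms over $V$ are the null-homotopies of $s$ in $E\otimes A$. They form a discrete space, consisting of the maps
$$
e\longmapsto e+q(c,e)u,\qquad c\in E|_L.
$$

The complex $\Omega=A\otimes\delta E$ has $H^{-1}=\delta E|_L$ and $H^{-2}=u\,\delta E|_L$, and no other cohomology. The map $\delta:H^{-1}(A)\to H^{-1}(\Omega)$ is injective. Hence $H^{-1}(\DR)=u\,\delta E|_L$, and $H^i(\DR)=0$ for $i<-1$. So the space of $f$-lockings is also discrete, and it is a torsor under $u\,\delta E|_L$.

The endomorphism given by $c$ changes $\lambda_q$ by $u\,\delta\big(2c+q(c,c)u\big)$. If this vanishes, then $c$ is a multiple of $u$. Then $q(c,c)=0$, and so $c=0$. This proves contractibility, and the models glue.

The complex $\TT_{\bL/U}[1]|_L$ is an orthogonal bundle of rank $4$, locally equal to $E|_L$. The natural map to it from $N_{L/U}$ is locally $ds$. It embeds $\Lambda=N_{L/Y_1}$ as the maximal isotropic subbundle $\langle a,u\rangle$, which gives an orientation. As $N_{X/Y_1}$ is trivial, $\det\Lambda\cong\ell|_L$. So $S_\Lambda\otimes\ell_0|_L$ is a spinor bundle, and $\bL$ is spin.
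\end{proof}

Let $(S,s)$ be the Clifford factorisation of the model \eqref{model}. On $Y_1$, the section $s$ is the regular section $(x,\sigma)$ of $\langle a,u\rangle$. On $Y_2$, it is the regular section $(y,\sigma)$ of $\langle b,u\rangle$. These two maximal isotropic subbundles have opposite signs. So $\mu=(S,s)$ locally satisfies the following condition.
\begin{equation}\label{cond}
\parbox{0.8\textwidth}{The cohomology of each of $\mu|_{Y_1}$ and $\mu|_{Y_2}$ is a line bundle on $L$, concentrated in one parity, and the two parities are opposite.}
\end{equation}

\subsection{The obstruction}
For a coherent sheaf $m$ on $X$, let
$$
o(m)=\kappa\lrcorner\At(m)\ \in\ \Ext^2_X(m,m)
$$
be the contraction of its Atiyah class. For the inclusion $j:X\to Y$, there is an exact triangle \cite[Proposition 3.1]{HT}
\begin{equation}\label{HT}
m[1]\To Lj^*j_*m\To m\xrightarrow{\ o(m)\ }m[2].
\end{equation}

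\begin{lem}\label{lem:square}
Let $\mu$ be a factorisation of $\pm f$ on $U$, with flat quasi-coherent components, which satisfies \eqref{cond}. Then there is a line bundle $m$ on $L$ such that $o(m)^2=0$ in $\Ext^4_X(m,m)$.
\end{lem}

\begin{proof}
View the restrictions of $\mu$ to $Y_1$, $Y_2$ and $X$ as unbounded complexes, and let $j_i:X\to Y_i$ be the inclusions. After a shift, $\mu|_{Y_1}$ has cohomology $j_{1*}m$ in each even degree and $\mu|_{Y_2}$ has cohomology $j_{2*}m'$ in each odd degree. Here $m,m'$ are line bundles on $L$.

The functors $Lj_i^*$ have amplitude $[-1,0]$, and the components of $\mu$ are flat. So $G=\mu|_X$ is the derived restriction of both $\mu|_{Y_1}$ and $\mu|_{Y_2}$. Because every second cohomology sheaf of $\mu|_{Y_i}$ vanishes,
$$
\tau_{[-1,0]}G\cong Lj_1^*j_{1*}m,\qquad\tau_{[0,1]}G\cong Lj_2^*j_{2*}m'[-1].
$$
Comparing $\cH^0$ gives $m\cong m'$.

Consider the connecting maps of these two truncations,
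$$
k:\cH^0(G)\to\cH^{-1}(G)[2],\qquad k':\cH^1(G)\to\cH^0(G)[2].
$$
The automorphisms of $m$ are scalars. So by \eqref{HT}, both $k$ and $k'$ are nonzero multiples of $o(m)$. The connecting map of $\tau_{[-1,1]}G$ lifts $k'$ to $(\tau_{[-1,0]}G)[2]$. Hence $k[2]\circ k'=0$, that is, $o(m)^2=0$.
\end{proof}

\begin{lem}\label{lem:nosquare}
For every line bundle $m$ on $L$, we have $o(m)^2\ne0$.
\end{lem}

\begin{proof}
Contraction with $\kappa$ is an even derivation of the algebra $\bigoplus\Ext^q_X(m,m\otimes\Omega^p)$. It kills $o(m)$ and commutes with the trace. The trace is cyclic, and $\ch(m)=\tr\exp\At(m)$ with a suitable sign convention for $\At$ \cite{BF}. Therefore
$$
\kappa\lrcorner\kappa\lrcorner\ch_2(m)=\tr\big(o(m)^2\big),\qquad\kappa\lrcorner\kappa\lrcorner\ch_3(m)=\tr\big(o(m)^2\At(m)\big).
$$
Suppose that $o(m)^2=0$, so that both classes vanish.

By the Grothendieck-Lefschetz theorem, $m$ is the restriction of a line bundle on $X$. Call its first Chern class $\alpha$, and put $\beta=\alpha-c_1(\ell)$. Then $\ch(m)=e^\alpha-e^\beta$. Let $n_\alpha,n_\beta\in\Z$ be the coefficients of $P$ in $\alpha,\beta$. They are different, by the choice of $\ell$. Since $\kappa\lrcorner\alpha=n_\alpha\omega$ and $\kappa\lrcorner\beta=n_\beta\omega$, the two vanishings read
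$$
(n_\alpha^2-n_\beta^2)\,\omega^2=0,\qquad\omega^2\,(n_\alpha^2\alpha-n_\beta^2\beta)=0.
$$
The first gives $n_\alpha^2=n_\beta^2$. The second then becomes $n_\alpha^2\,\omega^2c_1(\ell)=0$. By \eqref{nonzero}, $n_\alpha=n_\beta=0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:counter}
The Lagrangian $\bL\to\Crit(f)$ of Lemma \ref{lem:lag} satisfies all the hypotheses of \cite[Conjecture 1.2]{JS}. There is no matrix factorisation $\mu$ on $U$ with either of the following properties:
\begin{enumerate}
\item $\mu$ is \'etale locally isomorphic, up to shift, to the Clifford factorisation $(S,s)$,
\item $\cH^\bullet(\mu\otimes F)\cong\cH(F)$ for all $F\in\Coh(U,f)$.
\end{enumerate}
The same holds in the idempotent completion of the category of matrix factorisations.
\end{thm}

\begin{proof}
The map $L\to U$ is a closed immersion, hence proper. The other hypotheses hold by Lemma \ref{lem:lag}.

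Property (1) implies \eqref{cond}, because $L$ is connected. So does property (2), applied to the sheaves $F=\cO_{Y_1}$ and $F=\cO_{Y_2}$ with zero differential. By Lemmas \ref{lem:square} and \ref{lem:nosquare}, no factorisation with flat quasi-coherent components satisfies \eqref{cond}.

An object of the idempotent completion is represented by a mapping telescope of matrix factorisations. Its components are flat, so the same argument applies.
\end{proof}

\end{document}
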